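# Non-vanishing of $p$-adic heights on CM abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the non-vanishing conjecture for the cyclotomic $p$-adic height on every $p$-ordinary CM abelian variety over every number field. More precisely, every linear relation with algebraic coefficients between such heights also holds between the Néron–Tate heights. This gives Schneider's non-degeneracy conjecture when the Mordell–Weil group is multiplicity-free. It also shows that the $p$-adic $L$-function of an ordinary weight two CM newform of analytic rank one has a simple zero. For a $p$-ordinary abelian variety over $\mathbb Q$ of dimension $g$ and rank $r$, with or without CM, we prove that the height pairing has rank at least $r/2-g$.

## 1. Introduction

Fix a prime $p$, put $k=\overline{\mathbb Q}_p$, and fix embeddings of $\overline{\mathbb Q}$ in $k$ and in $\mathbb C$. Write $\log$ for the $p$-adic logarithm with $\log p=0$, and $\ln$ for the real logarithm. Let $\mathcal L\subset k$ be the $\overline{\mathbb Q}$-vector space spanned by $1$ and the numbers $\log\beta$, for $\beta\in\overline{\mathbb Q}^\times$.

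Let $A$ be an abelian variety over a number field $F$. We call $A$ *CM* if $\operatorname{End}(A_{\overline{\mathbb Q}})\otimes\mathbb Q$ contains a commutative semisimple algebra of dimension $2\dim A$. We call $A$ *$p$-ordinary* if it has potentially good ordinary reduction at all primes above $p$. In that case, besides the Néron–Tate pairing $\langle\ ,\ \rangle_\infty$, there is the canonical cyclotomic height pairing of Schneider [Sc] and Mazur–Tate [MT],
$$\langle\ ,\ \rangle_p:A(F)\times A^\vee(F)\longrightarrow\mathbb Q_p .$$

Schneider's conjecture says that this pairing is non-degenerate. The weaker *non-vanishing conjecture* says that it is non-zero when the rank is positive. One also asks for non-vanishing on each isotypic component for endomorphisms and Galois automorphisms, since these components are what $p$-adic Gross–Zagier formulas compute. See [BD, §1].

### Previous results

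* Bertrand [Be1, Be2] proved non-vanishing for CM elliptic curves. His results cover the cyclotomic height over $\mathbb Q$ and, over number fields, the height attached to one prime $\mathfrak p\mid p$ of the CM field. They include the non-orthogonality of independent points. I quote them as reported in [AH, Theorem A.1], [BD] and [CF, §2].
* Disegni [Di] and Burungale–Disegni [BD] proved *generic* non-vanishing in higher dimension. The result of [BD] concerns simple self-dual CM abelian varieties of root number $-1$ over a CM field, under conditions on that field and on $p$. It holds outside an unspecified, non-Zariski-dense set of characters in an anticyclotomic family.
* At supersingular primes, which we do not consider, non-vanishing is known for elliptic curves over $\mathbb Q$ (see [BD, §1]).

Apart from numerical verifications, [BD, §1] records no case of non-degeneracy in rank greater than one. The recent account [Ba, §15] reports the same.

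### New results

**Theorem A.** *Let $A/F$ be a $p$-ordinary CM abelian variety. For finitely many $x_j\in A(F)$, $y_j\in A^\vee(F)$ and $b_j\in\overline{\mathbb Q}$,*
$$\sum_j b_j\langle x_j,y_j\rangle_\infty\neq0\quad\Longrightarrow\quad\sum_j b_j\langle x_j,y_j\rangle_p\notin\mathcal L .$$
*Moreover:*

1. *If $\varphi$ is a polarization and $x\in A(F)$ has infinite order, then $\langle x,\varphi x\rangle_p$ is transcendental. In particular it is non-zero.*
2. *No non-zero element of $A(F)\otimes\overline{\mathbb Q}$ lies in the kernel of $\langle\ ,\ \rangle_p$.*
3. *Suppose $F=\mathbb Q$ and $x\in A(\mathbb Q)$ generates a Zariski dense subgroup. Then $\varphi\mapsto\langle x,\varphi x\rangle_p \bmod\mathcal L$ is injective on the symmetric elements of $\operatorname{Hom}_{\mathbb Q}(A,A^\vee)\otimes\overline{\mathbb Q}$.*

**Theorem B.** *Let $A/\mathbb Q$ be a $p$-ordinary abelian variety of dimension $g$ and Mordell–Weil rank $r$, not necessarily CM. Then $\langle\ ,\ \rangle_p$ has rank at least $r/2-g$. In particular, the non-vanishing conjecture holds for every elliptic curve over $\mathbb Q$ of rank at least $3$, at every ordinary prime.*

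**Corollary 1.** *Let $A/F_0$ be a $p$-ordinary CM abelian variety and $F/F_0$ a finite Galois extension. Regard $A(F)\otimes\overline{\mathbb Q}$ as a module over*
$$R=\operatorname{End}_{F_0}(A)\otimes\overline{\mathbb Q}[\operatorname{Gal}(F/F_0)].$$
*The height pairing is non-zero on every non-zero isotypic component. If the module is multiplicity-free, then Schneider's conjecture holds for $A/F$.*

Thus the pairing on the $\chi$-part studied in [BD] is non-zero for *every* finite-order character $\chi$ for which that part is non-zero. Only ordinarity is needed.

**Corollary 2.** *Let $f$ be a weight two newform with CM by $K$, and let $p$ split in $K$. Let $A_f/\mathbb Q$ be the associated abelian variety, of dimension $d$ and rank $r$. The height pairing on $A_f(\mathbb Q)$ has rank at least $r/4$, and it is non-degenerate if $r\le d$.*

For example, let $q>3$ be a prime with $q\equiv3\pmod 8$, and let $h$ be the class number of $K=\mathbb Q(\sqrt{-q})$. The $\mathbb Q$-simple variety $A_f$ attached to Gross's curve $A(q)$ has dimension $h$, and it has rank $h$ by [MY]. So Schneider's conjecture holds, at all primes split in $K$, for $\mathbb Q$-simple abelian varieties of arbitrarily large rank.

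**Corollary 3.** *Let $p$ be odd. Let $f\in S_2(\Gamma_0(N))$ be a newform with CM by a field in which $p$ splits, with $p\nmid N$ and $\operatorname{ord}_{s=1}L(f,s)=1$. Then*
$$\operatorname{ord}_{s=1}L_p(f,s)=1,$$
*as conjectured in* [MTT]. *As $f$ runs over all such forms of all levels, the numbers $L_p'(f,1)$ are linearly independent over $\overline{\mathbb Q}$ modulo $\mathcal L$.*

Here $L_p$ is normalized so that the modular symbols are algebraic.

We do not prove non-degeneracy in the presence of multiplicities, for example for a CM elliptic curve of rank two over $\mathbb Q$. Nor do we prove non-vanishing for non-CM elliptic curves of rank one or two.

### The method

The method is related to an idea of Bannai and Kobayashi [BK]. They treat the Kronecker function $\Theta(z,w)=\theta(z+w)/\theta(z)\theta(w)$ as a section of the Poincaré bundle, with one variable on the curve and the other on its dual. By comparing the actions of a complex multiplication $\alpha$ and of $\bar\alpha$, they show that reduced theta functions have algebraic expansions and agree with the canonical $p$-adic theta functions. They apply this at torsion points.

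At non-torsion points, $\log\Theta$ is essentially the local height. Its $z$-derivative contains the non-algebraic term $\theta'(w)/\theta(w)$, which obstructs the theory of linear forms in logarithms. Comparing $\alpha$ with $\bar\alpha$ removes this term:
$$
\begin{aligned}
(\alpha-\bar\alpha)\log\Theta(z,w)={}&\big[\log\Theta(z,\bar\alpha w)-\bar\alpha\log\Theta(z,w)\big]\\
&-\big[\log\Theta(\alpha z,w)-\alpha\log\Theta(z,w)\big]+\log\frac{\Theta(\alpha z,w)}{\Theta(z,\bar\alpha w)} .
\end{aligned}
$$
The last quotient is a rational function on the square of the curve. So are the $w$-derivative of the first bracket and the $z$-derivative of the second.

In §3 we carry out this cancellation for every CM abelian variety, including non-simple ones. In §4 we combine the local heights at all places above $p$ into a single local height on a larger CM variety. This is what excludes cancellation between places.

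The use of transcendence theory for $p$-adic heights is due to Bertrand. Burungale, Skinner and Wan [BSW] recently applied the $p$-adic analytic subgroup theorem to eigencomponents of abelian logarithms. The multiplicity-one argument is modelled on the Ax–Brumer proof of Leopoldt's conjecture for abelian fields. Theorem B is an analogue of Waldschmidt's bound for the Leopoldt defect [Wa]. Its proof uses an interpolation determinant in the sense of M. Laurent, with positivity of the Néron–Tate height in place of a zero estimate.

## 2. Heights

We recall the construction of [MT, §§1, 3, 5]. Let $\mathcal P_A$ be the Poincaré bundle with its zero section removed. It is a biextension of $(A,A^\vee)$ by $\mathbb G_m$. Its restriction to $A\times\{y\}$ is the extension of $A$ by $\mathbb G_m$ with class $y\in A^\vee=\operatorname{Ext}^1(A,\mathbb G_m)$. For $f:A\to B$ there are canonical isomorphisms
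$$(f\times1)^*\mathcal P_B\simeq(1\times f^\vee)^*\mathcal P_A,\qquad \mathcal P_{A^\vee}\simeq\mathrm{swap}^*\mathcal P_A. \tag{1}$$

Suppose $A$ has good ordinary reduction over a finite extension $L$ of $\mathbb Q_p$. Over the product of the formal groups of $A$ and $A^\vee$, the biextension has a unique formal trivialization. Dividing by it and taking $\log$ gives a function that extends uniquely, by bi-additivity, to the *local height*
$$\lambda_A:\mathcal P_A(k)\to k .$$
It has the following properties.

* **(L1)** It is additive for both partial group laws, and $\lambda_A(c\xi)=\log c+\lambda_A(\xi)$ for $c\in k^\times$.
* **(L2)** It is $L$-valued and locally $L$-analytic on $\mathcal P_A(L)$, for every finite extension $L/\mathbb Q_p$ over which $A$ is defined.
* **(L3)** It is preserved by the isomorphisms (1).

Let $A/F$ be $p$-ordinary, and let $\xi\in\mathcal P_A(F)$ lie above $(x,y)$. Up to a non-zero rational normalization,
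$$\langle x,y\rangle_p=\sum_{v\nmid\infty}n_v(\xi)\log \mathrm Nv-\sum_{\sigma:F\to\overline{\mathbb Q}}\lambda_{\sigma A}(\sigma\xi). \tag{2}$$
Here $n_v(\xi)\in\mathbb Q$ is Néron's local symbol, which is zero for almost all $v$. The biextension extends canonically over the identity components of the Néron models, and $n_v$ vanishes on the $v$-integral points of this extension.

If in (2) we replace $\log$ by $\ln$, and $\lambda$ by $\ln\|\cdot\|$ for the canonical metric, we get $[F:\mathbb Q]\langle x,y\rangle_\infty$. With this normalization, $\langle\ ,\ \rangle_\infty$ is independent of $F$ and invariant under conjugation of $(A,x,y)$. Both global pairings are Galois invariant. Both satisfy $\langle fx,y\rangle=\langle x,f^\vee y\rangle$ and are unchanged when $A$ and $A^\vee$ are exchanged.

Now let $A/\overline{\mathbb Q}$ be ordinary at the place given by $\overline{\mathbb Q}\subset k$. For algebraic points $x,y$, choose $\xi\in\mathcal P_A(\overline{\mathbb Q})$ above $(x,y)$ and put
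$$[x,y]_A=\lambda_A(\xi)\bmod\mathcal L\ \in k/\mathcal L .$$
By (L1) this is well defined and bi-additive. We extend it $\overline{\mathbb Q}$-bilinearly. We also extend duality and the functor $\operatorname{Lie}$ $\overline{\mathbb Q}$-linearly to $\operatorname{Hom}\otimes\overline{\mathbb Q}$. By (L3),
$$[fx,y]_B=[x,f^\vee y]_A,\qquad[x,y]_A=[y,x]_{A^\vee}. \tag{3}$$
By (2),
$$\langle x,y\rangle_p\bmod\mathcal L=-\sum_\sigma[\sigma x,\sigma y]_{\sigma A}. \tag{4}$$

## 3. Linear independence of local heights

In this section, abelian varieties and homomorphisms are defined over $\overline{\mathbb Q}$, and the abelian varieties are ordinary at the fixed place. Call $x\in A(\overline{\mathbb Q})$ *dense* if $\mathbb Zx$ is Zariski dense in $A$. Non-zero multiples of a dense point are dense.

We use the $p$-adic version of Wüstholz's analytic subgroup theorem, due to Matev [Ma] and Fuchs–Pham [FP, Theorem 2.2].

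**Analytic subgroup theorem.** *Let $G/\overline{\mathbb Q}$ be a commutative algebraic group and $V\subset\operatorname{Lie}G$ a non-zero $\overline{\mathbb Q}$-subspace. Let $\gamma\in G(\overline{\mathbb Q})$ lie in a compact subgroup of $G(\mathbb C_p)$, and suppose $0\ne\log_G\gamma\in V\otimes\mathbb C_p$. Then some algebraic subgroup $H\subset G$ over $\overline{\mathbb Q}$ contains $\gamma$ and satisfies $\operatorname{Lie}H\subset V$.*

**Proposition 3.1.** *Let $x\in A(\overline{\mathbb Q})$ be dense. Let $\psi\in\operatorname{Hom}(A,A^\vee)\otimes\overline{\mathbb Q}$ be non-zero, and suppose $\operatorname{Lie}\psi=0$. Then $[\psi x,x]_{A^\vee}\neq0$.*

*Proof.* Write $\psi=\sum_{i=1}^nc_if_i$, where $f_1,\dots,f_n\in\operatorname{Hom}(A,A^\vee)$ are $\mathbb Z$-linearly independent and the $c_i\in\overline{\mathbb Q}$ are not all zero. Choose a number field $F\subset\overline{\mathbb Q}$ over which $A$, $x$, the $f_i$ and the $c_i$ are defined. Let $L$ be its closure in $k$.

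*Step 1: a semi-abelian variety without characters.* Let $\pi:G_0\to A^\vee$ be the restriction of $\mathcal P_{A^\vee}$ to $A^\vee\times\{x\}$. Put
$$G=\{(a,g_1,\dots,g_n)\in A\times G_0^n:\ \pi(g_i)=f_i(a)\text{ for all }i\},$$
with projections $q:G\to A$ and $q_i:G\to G_0$. This is an extension of $A$ by $\mathbb G_m^n$.

Its pushout along a character $m\in\mathbb Z^n$ is $(\sum m_if_i)^*G_0$, which has class $(\sum m_if_i)^\vee x$. Since $x$ is dense and the $f_i$ are independent, this class is non-zero for $m\ne0$.

A homomorphism $G\to\mathbb G_m$ splits the pushout along its own restriction to $\mathbb G_m^n$. That restriction is therefore trivial. So the homomorphism factors through $A$, and is trivial. A homomorphism $G\to\mathbb G_a$ also kills the torus, and is trivial for the same reason.

*Step 2: an algebraic differential.* Define
$$\Lambda:G(L)\to L,\qquad\Lambda(g)=\sum_ic_i\,\lambda_{A^\vee}(q_ig).$$
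By (L1) and (L2), this is a locally analytic homomorphism. Hence $\Lambda=\omega\circ\log_G$ on some compact open subgroup $U\subset G(L)$, where $\omega$ is an $L$-linear form on the Lie algebra. We claim that $\omega$ is non-zero and defined over $F$.

Choose an $F$-linear form $\omega_0$ on $\operatorname{Lie}G_0$ that restricts to $dt/t$ on $\operatorname{Lie}\mathbb G_m$. The differential of $\lambda_{A^\vee}|_{G_0(L)}$ has the same restriction. It therefore equals $\omega_0+\pi^*\eta$ for some $L$-linear form $\eta$ on the Lie algebra of $A^\vee$. Since $\pi q_i=f_iq$, we get
$$\omega=\sum_ic_i\,q_i^*\omega_0+\eta\circ\operatorname{Lie}\psi\circ\operatorname{Lie}q=\sum_ic_i\,q_i^*\omega_0 .$$
This form is defined over $F$. Its restriction to the torus is $\sum c_i\,dt_i/t_i\neq0$, which proves the claim.

*Step 3: an algebraic point.* The subgroup $q(U)$ is open in the compact group $A(L)$, so it contains $ax$ for some integer $a\ge1$. The fibre $q^{-1}(ax)$ is isomorphic to $\mathbb G_m^n$ over $F$, so its $F$-points are dense in its $L$-points. Hence there is $\gamma\in U\cap G(F)$ with $q(\gamma)=ax$. By definition,
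$$\Lambda(\gamma)\bmod\mathcal L=\sum_ic_i[f_i(ax),x]_{A^\vee}=a[\psi x,x]_{A^\vee}.$$

*Step 4: transcendence.* Suppose this class is zero. Then
$$\omega(\log_G\gamma)=b_0+\sum_{j=1}^\ell b_j\log\beta_j$$
with $b_j\in\overline{\mathbb Q}$ and $\beta_j\in\overline{\mathbb Q}^\times$. Replacing $\beta_j$ by $\beta_j^up^v$ for suitable integers $u>0$ and $v$, we may assume that each $\beta_j$ is $p$-adically close to $1$. After removing redundant terms, we may also assume that the $\beta_j$ are multiplicatively independent.

Apply the analytic subgroup theorem to
$$G'=G\times\mathbb G_m^\ell\times\mathbb G_a,\qquad\gamma'=(\gamma,\beta_1,\dots,\beta_\ell,1),$$
and to the hyperplane $V=\ker\big(\omega-\sum_{j\ge1} b_j\,du_j/u_j-b_0\,du_0\big)$. Here $u_1,\dots,u_\ell,u_0$ are the coordinates on the new factors. The last coordinate shows that $\log_{G'}\gamma'\ne0$. We obtain a proper algebraic subgroup $H\subset G'$ containing $\gamma'$.

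As $ax$ is dense, $H$ maps onto $A$. So $G'/H$ is a non-trivial quotient of $\mathbb G_m^{n+\ell}\times\mathbb G_a$. Consequently, some non-trivial homomorphism from $G'$ to $\mathbb G_m$ or $\mathbb G_a$ kills $\gamma'$. By Step 1 it is trivial on $G$. It is therefore a non-trivial monomial in $u_1,\dots,u_\ell$ or a non-zero multiple of $u_0$. Neither kills $(\beta_1,\dots,\beta_\ell,1)$, a contradiction. ∎

Complex multiplication enters only through the next lemma.

**Lemma 3.2.** *If $A$ is CM, there is $e\in\operatorname{End}(A)\otimes\overline{\mathbb Q}$ with $\operatorname{Lie}e=1$ and $\operatorname{Lie}e^\vee=0$.*

*Proof.* Let $M\subset\operatorname{End}(A)\otimes\mathbb Q$ be commutative and semisimple of dimension $2\dim A$. By comparison with Betti cohomology, $H^1_{\rm dR}(A)$ is a faithful $M\otimes\overline{\mathbb Q}$-module. Counting dimensions, each character of $M$ occurs in it exactly once. Consider the exact sequence
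$$0\to(\operatorname{Lie}A)^*\to H^1_{\rm dR}(A)\to\operatorname{Lie}A^\vee\to0 .$$
An element $\alpha\in M$ acts on the first term by the transpose of $\operatorname{Lie}\alpha$, and on the last by $\operatorname{Lie}\alpha^\vee$. These two terms have no character in common. Take for $e$ the sum of the primitive idempotents of $M\otimes\overline{\mathbb Q}$ belonging to the characters of the first term. ∎

**Theorem 3.3.** *Let $A$ be CM, let $x\in A(\overline{\mathbb Q})$ be dense, and let $\varphi\in\operatorname{Hom}(A,A^\vee)\otimes\overline{\mathbb Q}$. Then*
$$[x,\varphi x]_A=0\iff\varphi+\varphi^\vee=0 .$$

*Proof.* By (3), $[x,\varphi x]_A=[\varphi x,x]_{A^\vee}=[x,\varphi^\vee x]_A$. Hence
$$2[x,\varphi x]_A=[x,(\varphi+\varphi^\vee)x]_A. \tag{5}$$
This proves one implication.

Suppose now that $\varphi+\varphi^\vee\ne0$. With $e$ as in Lemma 3.2, put
$$\psi=\varphi(1-e)+e^\vee\varphi^\vee .$$
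Then $\operatorname{Lie}\psi=0$. Also $\psi^\vee=(1-e^\vee)\varphi^\vee+\varphi e$, so $\psi+\psi^\vee=\varphi+\varphi^\vee$. In particular $\psi\neq0$. By (5), (3) and Proposition 3.1,
$$[x,\varphi x]_A=[x,\psi x]_A=[\psi x,x]_{A^\vee}\ne0 .\qquad∎$$

## 4. Proof of Theorem A

Consider the point
$$w=(\sigma x_j,\sigma y_j)_{\sigma,j}\in\prod_{\sigma,j}(\sigma A\times\sigma A^\vee),$$
where $\sigma$ runs over the embeddings $F\to\overline{\mathbb Q}$. Let $B$ be the identity component of the Zariski closure of $\mathbb Zw$, and let $n$ be the number of components of that closure. Then $z=nw$ is a dense point of $B$.

Since $A$ is ordinary at *all* primes above $p$, each $\sigma A$ is ordinary at the fixed place. Being CM and being ordinary both pass to duals, products and abelian subvarieties. So Theorem 3.3 applies to $(B,z)$.

Let $u_{\sigma,j}:B\to\sigma A$ and $v_{\sigma,j}:B\to\sigma A^\vee$ be the projections, and put
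$$\varphi=\sum_{\sigma,j}b_j\,u_{\sigma,j}^\vee v_{\sigma,j}\in\operatorname{Hom}(B,B^\vee)\otimes\overline{\mathbb Q}.$$
By (3) and (4),
$$[z,\varphi z]_B=n^2\sum_{\sigma,j}b_j[\sigma x_j,\sigma y_j]_{\sigma A}=-n^2\sum_jb_j\langle x_j,y_j\rangle_p\bmod\mathcal L. \tag{6}$$
The Néron–Tate pairing satisfies the analogue of (3) and is invariant under conjugation. So the same computation gives
$$\tfrac12\langle z,(\varphi+\varphi^\vee)z\rangle_\infty=\langle z,\varphi z\rangle_\infty=n^2[F:\mathbb Q]\sum_jb_j\langle x_j,y_j\rangle_\infty .$$
If the last sum is non-zero, then $\varphi+\varphi^\vee\ne0$. Theorem 3.3 then shows that (6) is non-zero. This is the main assertion.

Part 1 follows because $\langle x,\varphi x\rangle_\infty>0$ for a polarization $\varphi$, and $\overline{\mathbb Q}\subset\mathcal L$.

For part 2, let $x\in A(F)\otimes\overline{\mathbb Q}$ be non-zero. The Néron–Tate pairing is non-degenerate over $\mathbb C$, so $\langle x,y\rangle_\infty\ne0$ for some $y\in A^\vee(F)$. Hence $\langle x,y\rangle_p\ne0$.

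Part 3 follows directly from (4) and Theorem 3.3. ∎

## 5. Proof of Theorem B

We may assume $r>0$. Choose a polarization $\varphi$ over $\mathbb Q$, and put
$$b(x,y)=\langle x,\varphi y\rangle_p,\qquad h_p(x)=b(x,x),\qquad h_\infty(x)=\langle x,\varphi x\rangle_\infty .$$
The form $b$ is symmetric. Let $\rho$ be its rank and put $m=g+\rho$. We must show that $r\le2m$.

*Step 1: an integer-valued function.* Let $\mathcal A^0$ be the identity component of the Néron model over $\mathbb Z$. Let $\mathcal M$ be the line bundle on $\mathcal A^0$ obtained by pulling back the extended Poincaré bundle along $(1,\varphi)$. Its generic fibre is ample. Choose a positive multiple $N$ of $2(p-1)$ and a section $s\in H^0(\mathcal A^0,\mathcal M^{\otimes N})$ with $s(0)\ne0$.

For $x\in\mathcal A^0(\mathbb Z)$, let $\xi_x$ be a generator of the free $\mathbb Z$-module $x^*\mathcal M$. It is unique up to sign, so
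$$D(x)=s(x)/\xi_x^{\otimes N}\in\mathbb Z$$
is well defined. All $n_v(\xi_x)$ vanish. Hence $h_p(x)=-\lambda_A(\xi_x)$ and $h_\infty(x)=-\ln\|\xi_x\|$. In particular,
$$|D(x)|=\|s(x)\|\,e^{Nh_\infty(x)}. \tag{7}$$

*Step 2: its $p$-adic form.* Choose a generator $\varepsilon$ of $\mathcal M$ on a Zariski neighbourhood of the zero section of $\mathcal A^0_{\mathbb Z_p}$. Normalize it so that $\varepsilon(0)$ is the unit element; then $\lambda_A(\varepsilon(0))=0$. By (L2), the function
$$\vartheta(x)=\frac{s(x)}{\varepsilon(x)^{\otimes N}}\exp\big(N\lambda_A(\varepsilon(x))\big)$$
is analytic near $0\in A(\mathbb Q_p)$, and $\vartheta(0)=D(0)\in\mathbb Z$.

If $x\in\mathcal A^0(\mathbb Z)$ is $p$-adically close to $0$, then $\xi_x=u\,\varepsilon(x)$ with $u\in\mathbb Z_p^\times$. We have $u^N\in1+2p\mathbb Z_p$ and $-\log u=h_p(x)+\lambda_A(\varepsilon(x))$. It follows that $Nh_p(x)\in2p\mathbb Z_p$ and
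$$D(x)=\vartheta(x)\exp(Nh_p(x)). \tag{8}$$

Let $z(x)\in\mathbb Q_p^g$ be the coordinates of $\log_Ax$. After rescaling these coordinates, $\vartheta(x)=\Phi(z(x))$ near $0$ for some $\Phi\in\mathbb Z_p[[Z_1,\dots,Z_g]]$. Since $b$ has rank $\rho$, we can write
$$2Nb(x,y)=2p\sum_{j=1}^\rho t_j(x)t_j'(y)$$
with homomorphisms $t_j,t_j':A(\mathbb Q)\to\mathbb Q_p$.

Choose a torsion-free subgroup $\Gamma\subset\mathcal A^0(\mathbb Z)$ of finite index in $A(\mathbb Q)$. Take it small enough that these local formulas hold on $\Gamma$, and that all $z_i,t_j,t_j'$ map $\Gamma$ into $p\mathbb Z_p$. For $x,y\in\Gamma$, formula (8) gives
$$D(x+y)=\exp(Nh_p(x))\,\exp(Nh_p(y))\,\Phi_y(w_x). \tag{9}$$
Here $w_x=(z(x),t(x))\in(p\mathbb Z_p)^m$, and
$$\Phi_y(Z,T)=\Phi(Z+z(y))\exp\Big(2p\sum_jT_jt_j'(y)\Big)\in\mathbb Z_p[[Z,T]].$$
The first two factors in (9) are $p$-adic units.

*Step 3: a non-zero determinant.* Put
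$$C=\max_{A(\mathbb R)}\|s\|,\qquad\delta=\tfrac12\|s(0)\|,\qquad\Omega=\{x\in A(\mathbb R):\|s(2x)\|>\delta\}.$$
The form $h_\infty$ is positive definite on $\Gamma\otimes\mathbb R$. After replacing $\Gamma$ by a large multiple, we may therefore assume
$$C\sum_{0\ne\gamma\in\Gamma}e^{-Nh_\infty(\gamma)}<\delta. \tag{10}$$

For large $X$, let $S=\{x\in\Gamma\cap\Omega:h_\infty(x)\le X\}$ and $n=\#S$. Then
$$n\ge cX^{r/2} \tag{11}$$
with $c>0$ independent of $X$. To see this, cover the compact group $A(\mathbb R)$ by finitely many sets $W$ with $W-W\subset\Omega$. One of them contains a fixed positive proportion of the points of $\Gamma$ of height at most $X/4$. Subtracting one such point from all the others gives elements of $S$.

Consider the integer $\Delta=\det\big(D(x+y)\big)_{x,y\in S}$, and the real matrix with entries
$$a_{xy}=D(x+y)\,e^{-2Nh_\infty(x)-2Nh_\infty(y)}.$$
By (7) and the parallelogram law,
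$$|a_{xy}|=\|s(x+y)\|\,e^{-Nh_\infty(x-y)} .$$
Thus $|a_{xx}|>\delta$, while $\sum_{y\ne x}|a_{xy}|<\delta$ by (10). The matrix is strictly diagonally dominant, and hence invertible. The absolute values in each row sum to at most $2C$. Therefore
$$0<|\Delta|\le(2C)^ne^{4NXn}. \tag{12}$$

*Step 4: divisibility.* By (9), $\Delta$ is a $p$-adic unit times $\det(\Phi_y(w_x))$. Expand each $\Phi_y$ in monomials. This writes the determinant as a convergent $\mathbb Z_p$-linear combination of determinants $\det(w_x^{\nu_y})_{x,y\in S}$, with $\nu_y\in\mathbb Z_{\ge0}^m$.

Such a determinant vanishes unless the $\nu_y$ are distinct, and it is divisible by $p^{\sum_y|\nu_y|}$. Put $J=\lfloor(n/2)^{1/m}\rfloor$. At most $J^m\le n/2$ multi-indices have total degree less than $J$. Hence
$$\operatorname{ord}_p\Delta\ge nJ/2 .$$
Comparing with (12) gives $\tfrac12J\ln p\le4NX+\ln(2C)$. Thus $n=O(X^m)$. By (11), letting $X\to\infty$ yields $r\le2m$. ∎

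## 6. Proofs of the corollaries

**Corollary 1.** The first assertion follows from Theorem A(2).

By functoriality and Galois invariance, the kernel of the pairing in $A(F)\otimes k$ is an $R\otimes_{\overline{\mathbb Q}}k$-submodule. The algebra $R$ is split semisimple. If $A(F)\otimes\overline{\mathbb Q}$ is multiplicity-free, every such submodule is a sum of isotypic components, and so is defined over $\overline{\mathbb Q}$. By Theorem A(2), the kernel is zero. Since $A(F)$ and $A^\vee(F)$ have the same rank, the pairing is non-degenerate. ∎

**Corollary 2.** By Shimura [Sh], $A_f$ is isogenous over $\overline{\mathbb Q}$ to a power of an elliptic curve with CM by $K$. So it is CM and $p$-ordinary.

The Hecke field has degree $d$, so $r=d\mu$ for an integer $\mu$. We may assume $\mu\ge1$. The space $A_f(\mathbb Q)\otimes k$ is a sum of $d$ Hecke eigenspaces of dimension $\mu$, each defined over $\overline{\mathbb Q}$. The kernel of the pairing is the sum of its intersections with these eigenspaces. By Theorem A(2), each intersection is a proper subspace. So the pairing has rank at least $d$, which settles the case $\mu=1$.

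In general, Theorem B now shows that the rank is at least $d\max(1,\mu/2-1)\ge d\mu/4$. ∎

**Corollary 3.** We use the following known facts about a form $f$ as in the statement.

* The variety $A_f$ is simple over $\mathbb Q$, and $\operatorname{End}_{\mathbb Q}(A_f)\otimes\mathbb Q$ is the totally real Hecke field $M_f$. Non-conjugate newforms give varieties that are not isogenous over $\mathbb Q$ [Ri].
* The space $A_f(\mathbb Q)\otimes\mathbb Q$ has dimension one over $M_f$ [GZ, KL].
* There is an imaginary quadratic field in which all primes dividing $2Np$ split, and whose character $\epsilon$ satisfies $L(f\otimes\epsilon,1)\neq0$ [BFH]. The $f$-component $P_f$ of the associated Heegner point is a non-zero element of $A_f(\mathbb Q)\otimes\overline{\mathbb Q}$ [GZ].
* Let $\varphi$ be a polarization of $A_f$. Perrin-Riou's $p$-adic Gross–Zagier formula [PR], divided by the non-zero algebraic number $L_p(f\otimes\epsilon,1)$, gives
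$$L_p'(f,1)=C_f\,\langle P_f,\varphi P_f\rangle_p,\qquad C_f\in\overline{\mathbb Q}^\times. \tag{13}$$

Take finitely many such forms. Let $A$ be the product of the varieties $A_f$, with one factor for each Galois orbit that occurs. Let $\varphi$ be a product polarization, and let $x\in A(\mathbb Q)$ have infinite order in every factor. The factors are $\mathbb Q$-simple and pairwise non-isogenous over $\mathbb Q$, and the Zariski closure of $\mathbb Zx$ is defined over $\mathbb Q$. So $x$ is dense.

Let $e_f\in\operatorname{End}_{\mathbb Q}(A)\otimes\overline{\mathbb Q}$ be the idempotent belonging to $f$. Then $P_f$ is a non-zero algebraic multiple of $e_fx$. The Rosati involution is trivial on the totally real fields $M_f$. Hence the elements $\varphi e_f$ are symmetric, and
$$\langle e_fx,\varphi e_fx\rangle_p=\langle x,\varphi e_fx\rangle_p .$$
The $\varphi e_f$ are linearly independent over $\overline{\mathbb Q}$. By Theorem A(3) and (13), the numbers $L_p'(f,1)$ are linearly independent modulo $\mathcal L$. In particular each is non-zero. Finally, $L_p(f,1)=0$ by the interpolation property, so the zero is simple. ∎
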